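\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The S-inequality without symmetry]{The Ehrhard inequality with prescribed barycenters\\ and the S-inequality without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K,L\subset\R^n$ be convex sets. Let $I,J\subset\R$ be the intervals which have the same Gaussian measures as $K,L$, and whose Gaussian barycenters are nonnegative and lie at the same distances from the origin as those of $K,L$. We show that
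$$\gamma_n(aK+bL)\ge\gamma_1(aI+bJ)$$
holds for all $n$, $K$ and $L$ exactly when $a\geq1$ and $b\ge 1$. For a single set we prove that, among all convex sets of given Gaussian measure and barycenter, the dilates of a strip grow the slowest, and that strips are the only extremizers. This removes the symmetry assumption from the S-inequality of Lata\l a and Oleszkiewicz, and gives a new proof of it by the maximum principle. In particular, the S-inequality holds verbatim for every convex set with Gaussian barycenter at the origin.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma=\gamma_n$ be the standard Gaussian measure on $\R^n$. Denote by $\varphi$ and $\Phi$ the density and the distribution function of $\gamma_1$. Set $\cI=\varphi\circ\Phi^{-1}$ and $\Psi(r)=\gamma_1([-r,r])$. Convex sets are always assumed to have nonempty interior and to differ from $\R^n$. A \emph{strip} is a set $\{x:\langle x,e\rangle\in I\}$, where $|e|=1$ and $I$ is an interval or a half-line. We identify sets which differ by a null set.

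Let $E\subset\R^n$ be measurable with $0<\gamma(E)<1$. Then $|\int_E x\,d\gamma|\le\cI(\gamma(E))$, with equality only for half-spaces. If we slide an interval of measure $\gamma(E)$ from the symmetric position to the right, its first moment increases from $0$ to $\cI(\gamma(E))$. Hence there is a unique interval $I_E$ with
\begin{equation*}
\gamma_1(I_E)=\gamma(E),\qquad \int_{I_E}y\,d\gamma_1=\Big|\int_E x\,d\gamma\Big|.
\end{equation*}
It is a half-line exactly when $E$ is a half-space.

For convex $K,L$ and $a,b>0$ with $a+b\ge1$, the Ehrhard inequality \cite{Eh,Bo1,Bo2} gives
\begin{equation}\label{ehr}
\gamma(aK+bL)\ge\Phi\big(a\Phi^{-1}(\gamma(K))+b\Phi^{-1}(\gamma(L))\big).
\end{equation}
Ivanisvili \cite{Iv} characterized the smooth functions of two Gaussian averages that can serve as lower bounds in inequalities of this kind. The bound \eqref{ehr} is attained by half-spaces, whose barycenters are as far from the origin as possible. We ask what the sharp bound is when the barycenters are prescribed as well. The natural candidate is
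\begin{equation}\label{main}
\gamma(aK+bL)\ge\gamma_1(aI_K+bI_L).
\end{equation}

\begin{theorem}\label{th1}
Let $a,b>0$. Inequality \eqref{main} holds for all $n$ and all convex $K,L\subset\R^n$ if and only if $a\ge1$ and $b\ge1$. Moreover, for every convex $K$ and every $\lambda>1$,
\begin{equation}\label{S}
\gamma(\lambda K)\ge\gamma_1(\lambda I_K),
\end{equation}
with equality if and only if $K$ is a strip.
\end{theorem}

The parallel strips $I_K\times\R^{n-1}$ and $I_L\times\R^{n-1}$ give equality in \eqref{main}. So the theorem computes the exact minimum for all measures and all distances of the barycenters from the origin. By \eqref{ehr} on the line, the right hand side of \eqref{main} is at least that of \eqref{ehr}. The infinitesimal form of \eqref{S} is
\begin{equation}\label{moment}
\int_K(n-|x|^2)\,d\gamma\ge\int_{I_K}(1-y^2)\,d\gamma_1 .
\end{equation}
In other words, strips have the largest second moment among convex sets of given measure and barycenter.

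Two extreme cases of \eqref{S} are classical. The weaker bound $\gamma(\lambda K)\ge\Phi(\lambda\Phi^{-1}(\gamma(K)))$, which is sharp for half-spaces, goes back to Landau and Shepp \cite{LS} and is contained in \eqref{ehr}. For $K=-K$, inequality \eqref{S} is the S-inequality. It was conjectured by Shepp in 1969 and proved by Lata\l a and Oleszkiewicz \cite{LO}, after partial results in \cite{SZ,KS}. For symmetric sets \eqref{main} also follows from \cite{LO}, by the argument of Section~\ref{suff}. The proof in \cite{LO} passes through an isoperimetric inequality involving the inradius, which is reduced to the plane by Ehrhard symmetrization. In the survey \cite[Section 5]{La}, Lata\l a asked whether symmetry can be dropped from that isoperimetric inequality, and noted that no functional version of the S-inequality was known. We bypass the isoperimetric inequality and remove symmetry from the S-inequality itself. We also obtain a functional version.

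Symmetry has recently been replaced by a centering condition in several other inequalities. These include the Gaussian correlation inequality \cite{NT}, the (B)-theorem and the dimensional Gaussian Brunn--Minkowski inequality (see \cite{MNT,PP} and the references there), and the logarithmic Brunn--Minkowski inequality \cite{OA,LSX}. As far as we know, none of these works gives \eqref{S}, even for centered sets. Theorem~\ref{th1} needs no centering. It says nothing new about $a+b=1$, where \eqref{main} fails and the sharp bound for symmetric sets in a fixed dimension is the subject of Livshyts' conjecture \cite{Li}.

We follow the heat extension $u(x,t)$ of the indicator of $K$, as in the proofs of the Ehrhard inequality in \cite{Bo1,BH,IV,Iv}. The new step is to attach to every point $(x,t)$ the strip which has the same $u$ and the same $\nabla u$. The deficit in \eqref{moment} then satisfies a simple heat equation, whose source term has a sign because of two matrix inequalities. One of them follows from the Ehrhard inequality. The other holds for arbitrary sets, and we prove it by a maximum principle for matrices in the style of Hamilton \cite{Ha}. Comparison with a one-dimensional model matched in value and gradient is familiar from eigenvalue estimates \cite{Kr,BQ}.

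Section~\ref{proof} contains the proof of Theorem~\ref{th1}, and Section~\ref{app} contains applications. Two elementary lemmas are proved in the Appendix.

\section{Proof of Theorem~\ref{th1}}\label{proof}

\subsection{The necessity condition}
Suppose $b<1$. Let $K\subset\R^n$ be the unit ball, and let $L$ be the centered ball of measure $1/2$. The radius of $L$ is $(1+o(1))\sqrt n$, so $\gamma(aK+bL)\to0$ as $n\to\infty$. On the other hand $0\in I_K$ and $I_L$ does not depend on $n$, so $\gamma_1(aI_K+bI_L)\ge\gamma_1(bI_L)>0$. Thus \eqref{main} fails for large $n$. The case $a<1$ is symmetric.

\subsection{The sufficiency}\label{suff}
For $r>0$ and $c\in\R$ set
$$U(r,c)=\gamma_1([c-r,c+r]).$$
This function increases in $r$, is even in $c$, and decreases in $|c|$. If $E$ is not a half-space, write $I_E=[c_E-r_E,c_E+r_E]$. Let $\bc_E\in\R^n$ be the vector of length $c_E$ pointing in the direction of $\int_Ex\,d\gamma$. We say that a set $E$ \emph{dominates} the pair $(r,\bc)$ if
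$$\gamma(E-y)\ge U(r,|y-\bc|)\qquad\text{for all }y\in\R^n .$$
We will prove the following stronger form of \eqref{S}.

\begin{theorem}\label{th2}
\begin{itemize}
\item[(i)] Every measurable set $E$ with $0<\gamma(E)<1$, other than a half-space, dominates $(r_E,\bc_E)$.
\item[(ii)] Let a convex set $K$ dominate $(r,\bc)$. Let $A$ be a linear map with $|Ax|\ge\lambda|x|$ for all $x$, where $\lambda\ge1$. Then $AK$ dominates $(\lambda r,A\bc)$. If $A=\lambda\Id$ with $\lambda>1$, and $K$ is not a strip, then the inequality is strict for every $y$.
\end{itemize}
\end{theorem}

Let us first deduce Theorem~\ref{th1}. Half-spaces give equality in \eqref{S}. In \eqref{main} a half-space can be exhausted from inside by strips of finite width. So we may assume that $K$ and $L$ are not half-spaces. Taking $A=\lambda\Id$ and $y=0$ in Theorem~\ref{th2} gives \eqref{S} together with its equality cases.

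Put $r=ar_K+br_L$ and $\bc=a\bc_K+b\bc_L$. Since $a,b\ge1$, the numbers $\lambda_1=r/r_K$ and $\lambda_2=r/r_L$ are at least $1$. By Theorem~\ref{th2}, both $K'=\lambda_1(K-\bc_K)$ and $L'=\lambda_2(L-\bc_L)$ dominate $(r,0)$. With $\theta=br_L/r\in(0,1)$ we have
$$aK+bL-\bc-y=(1-\theta)(K'-y)+\theta(L'-y).$$
As $\gamma$ is log-concave, this set has measure at least $U(r,|y|)$. Thus
\begin{equation}\label{sum}
aK+bL\quad\text{dominates}\quad(ar_K+br_L,\ a\bc_K+b\bc_L).
\end{equation}
In particular $\gamma(aK+bL)\ge U(r,|\bc|)\ge U(r,ac_K+bc_L)$, which is \eqref{main}.

\begin{remark}
We used only $ar_K+br_L\ge\max(r_K,r_L)$. So \eqref{main} also holds for smaller $a,b$, as long as $aI_K+bI_L$ is at least as long as each of the bounded intervals $I_K$ and $I_L$. We do not know the sharp bound in the remaining cases with $a+b>1$.
\end{remark}

The rest of this section is the proof of Theorem~\ref{th2}.

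\subsection{Strips as coordinates}\label{coord}
For $r>0$ and $c\ge0$ put
\begin{gather*}
u=U(r,c),\qquad p=\varphi(r-c)-\varphi(r+c),\qquad \Sigma=\varphi(r-c)+\varphi(r+c),\\
s=rc,\qquad \tau=\frac p\Sigma=\tanh s,\qquad T=s\coth s,\qquad \Theta=\frac{\sinh 2s}{2s},\\
P=\frac pc,\qquad G=r\Sigma-cp=P(T-c^2),\qquad C=r\Sigma(1-\tau^2)=\frac P\Theta .
\end{gather*}
The numbers $u$, $p$ and $G$ are the integrals of $1$, $y$ and $1-y^2$ over $[c-r,c+r]$ with respect to $\gamma_1$. The functions $P,G,C$ extend to smooth even functions of $c$, and they coincide at $c=0$. Also $0<C\le P$, with $C<P$ for $c>0$. We have
$$U_r=\Sigma,\qquad U_c=-p,\qquad p_r=c\Sigma-rp,\qquad p_c=G.$$
The symbols $\partial_r,\partial_c$ will always refer to the coordinates $(r,c)$, while $\partial_p$ is taken at fixed $u$. The formulas above and a direct differentiation of $G$ give
\begin{equation}\label{dp}
\partial_p=\frac{\tau\partial_r+\partial_c}{C},\qquad G_p=-2c,\qquad P_p=-\frac{\Theta-1}{c},\qquad C-G=p(c-r\tau).
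\end{equation}

Now let $\bc=ce\in\R^n$ with $|e|=1$, and put $\bp=pe=-\nabla_{\bc}U(r,|\bc|)$. The map $(r,\bc)\mapsto(u,\bp)$ is a diffeomorphism of $(0,\infty)\times\R^n$ onto
$$\Omega=\{(u,\bp):\ 0<u<1,\ |\bp|<\cI(u)\}.$$
Indeed, we saw in the Introduction that it is a bijection, and its Jacobian is $\Sigma CP^{n-1}>0$. Define the matrices
$$M_0=\nabla^2_{\bc}U=-G\,e\otimes e-P(\Id-e\otimes e),\qquad \bC=C\,e\otimes e+P(\Id-e\otimes e).$$
They are smooth on $\Omega$, and $\partial\bc/\partial\bp=\bC^{-1}$ at fixed $u$.

Let $f:\R^n\to[0,1]$ be measurable. Assume that it is not $0$, not $1$, and not the indicator of a half-space. For $t>0$ set
$$u(x,t)=\int f(x+\sqrt t\,y)\,d\gamma(y),\qquad \bp=\sqrt t\,\nabla u,\qquad M=t\,\nabla^2u .$$
Then $\bp$ and $M$ are the integrals of $y$ and $y\otimes y-\Id$ against $f(x+\sqrt t\,y)\,d\gamma(y)$. Hence $(u,\bp)\in\Omega$, and all the quantities above become smooth functions of $(x,t)$. Put
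$$H=M-M_0,\qquad D=\sqrt t\,\nabla,\qquad \cL=t\,\partial_t-\tfrac t2\Delta .$$
The heat equation gives $\cL u=0$, $\cL\bp=\bp/2$ and $\cL M=M$. Moreover,
\begin{equation}\label{D}
D_j(u,\bp)=(p_j,Me_j)=-\partial_{c_j}(u,\bp)+(0,He_j).
\end{equation}

\begin{lemma}\label{chain}
For every smooth $F$ on $\Omega$ there is a smooth function $F^*$ on $\Omega$ such that
\begin{equation}\label{LF}
\cL F=F^*+\sum_{i,j}H_{ij}\,\partial_{c_j}(F_{p_i})-\frac12\sum_{i,j}(H^2)_{ij}F_{p_ip_j}.
\end{equation}
In particular, for $c>0$,
\begin{equation}\label{stars}
G^*=G+(n-1)P,\qquad P^*=P+\frac{G-P}{c^2}+\frac{(n-1)(\Theta-1)P}{2c^2}.
\end{equation}
\end{lemma}

\begin{proof}
By the chain rule, $\cL F=\frac12\langle\bp,\nabla_{\bp}F\rangle-\frac12\sum_jF''[w_j,w_j]$, where $w_j=D_j(u,\bp)$ and $F''$ is the Hessian in $(u,\bp)$. Inserting \eqref{D} gives \eqref{LF}.

Suppose that $F$ depends only on $u$ and $p=|\bp|$. Take $H=0$ and $e_1=e$. Each $j\ge2$ contributes $-P^2F_p/(2p)$. The remaining terms equal the value of $\cL F$ on the strip solution $U(r_0/\sqrt t,x_1/\sqrt t)$, which is
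$$F^\circ=-\tfrac12(rF_r+cF_c+F_{cc}).$$
Thus $F^*=F^\circ-(n-1)PF_p/(2c)$. On the strip solution $G=-\tr M$, so $G^\circ=G$. Similarly $p^\circ=p/2$, and therefore
$$P^\circ=\frac{p^\circ}{c}+\frac{p}{2c}+\frac{p_c}{c^2}-\frac{p}{c^3}=P+\frac{G-P}{c^2}.$$
Now \eqref{stars} follows from \eqref{dp}.
\end{proof}

\subsection{Arbitrary sets}
In this subsection $n=2$ until the last paragraph. Fix an orthonormal pair $\xi,\zeta$ and put $\Gamma=-\langle M_0\xi,\xi\rangle$. This is a smooth function on $\Omega$.

\begin{lemma}\label{alg}
If $H=h\,\zeta\otimes\zeta$ with $h\ge0$, then the right hand side of \eqref{LF} for $F=\Gamma$ is at least $\Gamma$.
\end{lemma}

\begin{proof}
By continuity we may assume $c>0$. Write $e=\cos\psi\,\xi+\sin\psi\,\zeta$, $\chi=\cos^2\psi$ and $\eta=\sin^2\psi$, so that $\Gamma=\chi G+\eta P$. Set
$$\ell=T-1,\qquad \vartheta=\Theta-1,\qquad i=T+\frac T\Theta-2,\qquad j=\frac{\Theta+1}2-T .$$
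These four functions of $s$ are nonnegative; for $i$ and $j$ see Lemma~\ref{wilker}. They satisfy
\begin{gather*}
\vartheta=2\ell+2j,\qquad \ell\vartheta-2j=\Theta i,\qquad \Theta(\ell-i)=\vartheta-\ell,\qquad P-G=P(c^2-\ell),\\
s\Theta'-\vartheta=2\Theta\ell,\qquad sT'-\ell=\ell-i,\qquad \tau\Theta T'=\vartheta .
\end{gather*}
We compute the three terms of \eqref{LF}.

Let $e^\perp=\partial_\psi e$. Since $\cL\bp=\bp/2$, we have $D\psi=Me^\perp/p$ and $\cL\psi=\langle Me,Me^\perp\rangle/p^2$. For $H=0$ this gives $D\psi=-e^\perp/c$ and $\cL\psi=0$, while $DG$ and $DP$ are parallel to $e$. Hence $\Gamma^*=\chi G^*+\eta P^*-(\chi-\eta)(P-G)/c^2$. By \eqref{stars},
\begin{equation}\label{t0}
\frac{c^2}{P}(\Gamma^*-\Gamma)=\chi\ell+\frac{\eta\vartheta}2=\ell\chi^2+(\ell+j)\eta^2+(2\ell+j)\chi\eta .
\end{equation}
The derivatives in the direction $\zeta$ are
$$\partial_{p_\zeta}=\sin\psi\,\partial_p+\frac{\cos\psi}{p}\,\partial_\psi,\qquad \partial_{c_\zeta}=\sin\psi\,\partial_c+\frac{\cos\psi}{c}\,\partial_\psi .$$
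Using \eqref{dp} we find
$$\Gamma_{p_\zeta}=-\frac{\vartheta}{c}\sin^3\psi-\frac{2\ell}{c}\sin\psi\cos^2\psi .$$
We also have
\begin{align*}
c^2\partial_c(\vartheta/c)&=2\Theta\ell,& c^2P\,\partial_p(\vartheta/c)&=2\Theta^2\ell+c^2\tau\Theta\Theta',\\
c^2\partial_c(\ell/c)&=\ell-i,& c^2P\,\partial_p(\ell/c)&=\vartheta-\ell+c^2\vartheta .
\end{align*}
Therefore
\begin{align}
c^2\,\partial_{c_\zeta}(\Gamma_{p_\zeta})&=-2\ell\chi^2-2\Theta\ell\eta^2-(4\ell+6j-2i)\chi\eta,\label{t1}\\
-\tfrac12c^2P\,\Gamma_{p_\zeta p_\zeta}&=\ell\chi^2+\Theta^2\ell\eta^2+(2\ell+5j)\chi\eta+c^2\big(\vartheta\chi\eta+\tfrac12\tau\Theta\Theta'\eta^2\big).\label{t2}
\end{align}
Put $z=h/P\ge0$. The quantity $c^2(\cL\Gamma-\Gamma)/P$ is the sum of \eqref{t0}, $z$ times \eqref{t1}, and $z^2$ times \eqref{t2}. Drop the last term of \eqref{t2}, which is nonnegative. What remains can be written in two ways:
\begin{align*}
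&\ell\chi^2(1-z)^2+\eta^2\big[j+\ell(1-\Theta z)^2\big]+\chi\eta\big[(2\ell+j)(1-z)^2+2iz+4jz(z-1)\big]\\
&\qquad=j\eta^2+\ell\big[\chi(1-z)+\eta(1-\Theta z)\big]^2+\chi\eta\big[j(1-z)^2+2iz+2\Theta i\,z(1-z)\big].
\end{align*}
The first expression is nonnegative for $z\ge1$, and the second for $0\le z\le1$.
\end{proof}

\begin{lemma}\label{per}
Let $f:\R^2\to(0,1)$ be smooth and doubly periodic. Then $H$ is positive definite on $\R^2\times(0,1]$.
\end{lemma}

\begin{proof}
For $t\le1$ the point $(u,\bp)$ stays in a compact subset of $\Omega$, and $M$ is bounded. As $t\to0$ we have $\bp\to0$ and $M\to0$ uniformly, so $H>0$ for $t\le t_1$, where $t_1>0$ is small. For a unit vector $\xi$ put $E=\langle H\xi,\xi\rangle=\langle M\xi,\xi\rangle+\Gamma$. Then $\cL E=E+(\cL\Gamma-\Gamma)$.

Suppose that at some point $H=E\,\xi\otimes\xi+h\,\zeta\otimes\zeta$ with $0\le E\le h$. The right hand side of \eqref{LF} is a polynomial in $H$ with bounded coefficients. So Lemma~\ref{alg} gives $\cL E\ge-N_0E$ at this point, where $N_0$ depends only on $f$.

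Take $N>N_0$. Choose $\delta>0$ so that $t^NE>\delta$ at $t=t_1$, for all $x$ and $\xi$. Assume that $t^NE$ reaches $\delta$ at some $t\in(t_1,1]$, and consider the first such time. By periodicity the value $\delta$ is attained at some $(x,\xi)$, and $E$ is the smallest eigenvalue of $H$ there. At this point $\cL(t^NE)\le0$, that is, $\cL E\le-NE$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}(i)]
First let $f$ be as in Lemma~\ref{per}, and fix $t=1$. By \eqref{D}, the map $X(x)=x+\bc(x)$ has derivative $\bC^{-1}H$, which is invertible. Since $\bc$ is bounded, $X$ is a proper local diffeomorphism of $\R^2$. Hence it is a bijection.

Put $\bc_0=\bc(0)=X(0)$, and define a smooth function $\rho$ by
$$U(\rho(y),|y-\bc_0|)=u(y).$$
Since $u$ is bounded away from zero, $\rho(y)\to\infty$ as $|y|\to\infty$. So $\rho$ attains its minimum. At a critical point $y$ of $\rho$, the function $u$ has the same value and gradient as $U(\rho(y),|\cdot-\bc_0|)$. This means that $r(y)=\rho(y)$ and $\bc(y)=\bc_0-y$. Thus $X(y)=X(0)$, so $y=0$. We conclude that $\rho\ge r(0)$, that is,
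\begin{equation}\label{dom}
u(y)\ge U(r(0),|y-\bc(0)|)\qquad\text{for all }y .
\end{equation}
Every measurable $f:\R^2\to[0,1]$ is a limit in $L^2(\gamma)$ of functions as in Lemma~\ref{per}. So \eqref{dom} holds whenever $(u(0),\bp(0))\in\Omega$.

Finally let $E\subset\R^n$ and $y\in\R^n$. Adding a dummy variable if necessary, assume $n\ge2$. Choose a two-dimensional subspace containing $y$ and $\int_Ex\,d\gamma$. Let $f$ be the function on this subspace obtained by integrating $\mathbf 1_E$ over the orthogonal complement. Then \eqref{dom} is the required inequality.
\end{proof}

\subsection{Convex sets}
Now let $f=\mathbf 1_K$, where $K\subset\R^n$ is convex and not a half-space. Apply Theorem~\ref{th2}(i) to $(K-x)/\sqrt t$. The two sides of the inequality have the same value and gradient at $y=0$. Comparing their Hessians gives
\begin{equation}\label{Hpos}
H\ge0 .
\end{equation}
Convexity enters through the following case of \eqref{ehr}.

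\begin{theoremA}[Ehrhard \cite{Eh}]
If $K$ is convex, then $x\mapsto\Phi^{-1}(\gamma(K-x))$ is concave.
\end{theoremA}

Equivalently, $M\le(\cI'(u)/\cI(u))\,\bp\otimes\bp$. By Lemma~\ref{wron} and \eqref{dp}, the right hand side is at most $(C-G)\,e\otimes e$. Hence
\begin{equation}\label{Q}
Q:=\bC-H=-M+(C-G)\,e\otimes e\ge0 .
\end{equation}
Consider the function
$$\cE=-\tr M-G=\tr Q-C .$$
At $(x,t)=(0,1)$ it is the deficit in \eqref{moment}.

\begin{lemma}\label{second}
We have $\cE\ge0$ everywhere. If $\cE$ vanishes at some point, then $K$ is a strip.
\end{lemma}

\begin{proof}
By \eqref{dp}, $\nabla_{\bp}G=-2\bc$ and $\nabla^2_{\bp}G=-2\bC^{-1}$. So Lemma~\ref{chain} gives
$$\cL G=G+(n-1)P-2\tr H+\tr(H\bC^{-1}H).$$
Also $\cL(-\tr M)=-\tr M=G+(n-1)P-\tr H$. Subtracting, we obtain the key identity
\begin{equation}\label{key}
\cL\cE=\tr(H-H\bC^{-1}H)=\tr(Q-Q\bC^{-1}Q).
\end{equation}
By \eqref{Hpos} and \eqref{Q}, the matrix $\Pi=\bC^{-1/2}Q\bC^{-1/2}$ satisfies $0\le\Pi\le\Id$. Hence
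$$\cL\cE=\tr\big(\bC(\Pi-\Pi^2)\big)\ge0 .$$

Assume first that $K$ is a bounded convex set with smooth boundary, and fix $t_0>0$. By \eqref{Q} we have $\cE\ge-C$. Also $C\le4r\varphi(r+c)$, so $C\to0$ when $(u,\bp)$ leaves the compact subsets of $\Omega$. This happens when $|x|\to\infty$ with $t\le t_0$, because then $u\to0$. It also happens when $t\to0$, uniformly in $x$. Indeed, along a subsequence the sets $(K-x)/\sqrt t$ then converge to $\emptyset$, to $\R^n$, or to a half-space.

Consequently, if $\cE(x_0,t_0)<0$, then for small $\varepsilon>0$ the function $\cE+\varepsilon t$ attains a negative minimum on $\R^n\times(0,t_0]$. At that point $\cL(\cE+\varepsilon t)\le0$, which contradicts $\cL\cE\ge0$. Thus $\cE\ge0$. The same follows for general $K$, by approximating it in measure by smooth bounded convex sets.

Suppose now that $\cE=0$ at some point. After a translation and a dilation of $K$, this point is $(0,1)$. It is an interior minimum, so $\cL\cE\le0$ there. Hence $\Pi$ is an orthogonal projection, and $\tr(\bC\Pi)=\tr Q=C$. Since $\bC\ge C\,\Id$, the range of $\Pi$ is spanned by a single unit vector $v$ with $\bC v=Cv$. If $c>0$, then $v=\pm e$. If $c=0$, we are free to choose $e=v$. In both cases \eqref{Q} gives $\langle Me,e\rangle=-G$.

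Let $S=\{x:|\langle x,e\rangle-c|\le r\}$. We have shown that $1$, $\langle x,e\rangle$ and $\langle x,e\rangle^2$ have the same integrals over $K$ and over $S$. Therefore
$$\int(\mathbf 1_S-\mathbf 1_K)\big(r^2-(\langle x,e\rangle-c)^2\big)\,d\gamma=0 .$$
The integrand is nonnegative, so $K=S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}(ii)]
After a translation we may assume $\bc=0$. Suppose $K\subset\{x:\langle x,v\rangle\le h\}$ with $|v|=1$. Domination at $y=Nv$ gives $\Phi(h-N)\ge U(r,N)$, and letting $N\to\infty$ gives $h\ge r$. Thus $K$ contains the open ball $B(0,r)$. If $K$ is a half-space, then $AK$ is a half-space containing $B(0,\lambda r)$, and the claim is clear. We exclude this case.

By the polar decomposition and rotation invariance, we may assume $A=\exp\Lambda$. Here $\Lambda$ is symmetric and $\Lambda\ge\kappa\,\Id$, with $\kappa=\log\lambda\ge0$. For $\sigma\in[0,1]$ set $K_\sigma=\exp(\sigma\Lambda)K$, and define a smooth function $\rho(y,\sigma)$ by
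$$U(\rho,|y|)=\gamma(K_\sigma-y).$$
Put $\tilde\rho=\lambda^{-\sigma}\rho$. We know that $\tilde\rho\ge r$ at $\sigma=0$, and we need the same at $\sigma=1$.

Let $u,\bp,M,Q,\cE$ now refer to the set $K_\sigma-y$. By the divergence theorem,
$$\partial_\sigma\gamma(K_\sigma-y)=-\tr(\Lambda M)-\langle\Lambda y,\bp\rangle .$$
Suppose that $\nabla_y\rho=0$ at some point. As in the proof of part (i), the coordinates of $(u,\bp)$ at this point are $(\rho,-y)$. Using \eqref{Q}, the last formula in \eqref{dp}, and $C+\rho\tau p=\rho\Sigma$, we get
$$\Sigma\,\rho_\sigma=\tr(\Lambda Q)+\rho\tau p\,\langle\Lambda e,e\rangle\ge\kappa(\tr Q+\rho\tau p)=\kappa(\cE+\rho\Sigma).$$
Hence, by Lemma~\ref{second},
\begin{equation}\label{mon}
\partial_\sigma\tilde\rho\ge\lambda^{-\sigma}\kappa\,\cE/\Sigma\ge0\qquad\text{whenever}\quad\nabla_y\tilde\rho=0 .
\end{equation}

Next we control large $y$. Let $0<r'<r''<r$. Since $K_\sigma\supset B(0,\lambda^\sigma r)$, for large $|y|$ we have
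$$\gamma(K_\sigma-y)\ge\delta\exp\big(-\tfrac12(|y|-\lambda^\sigma r'')^2\big),$$
with $\delta>0$ independent of $y$ and $\sigma$. On the other hand, $U(\lambda^\sigma r',|y|)\le\exp(-\frac12(|y|-\lambda^\sigma r')^2)$. Thus $\tilde\rho\ge r'$ outside a compact subset of $\R^n\times[0,1]$.

If $\tilde\rho<r$ somewhere, choose $r'<r$ and $\varepsilon>0$ so that $\tilde\rho+\varepsilon\sigma<r'$ somewhere. Then $\tilde\rho+\varepsilon\sigma$ attains its minimum, at a point with $\sigma>0$. There $\nabla_y\tilde\rho=0$ and $\partial_\sigma\tilde\rho\le-\varepsilon$, contrary to \eqref{mon}. Hence $\tilde\rho\ge r$.

Finally, suppose that $\lambda>1$ and $\tilde\rho(y,1)=r$ for some $y$. This point is a minimum, so $\nabla_y\tilde\rho=0$ and $\partial_\sigma\tilde\rho\le0$. By \eqref{mon}, $\cE=0$ there. By Lemma~\ref{second}, $K$ is a strip.
\end{proof}

\section{Applications}\label{app}

\subsection{Centered sets and the concentration function}
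For convex $K$ put
$$w(K)=\Psi^{-1}(\gamma(K)),\qquad w_*(K)=\sup_yw(K-y).$$
Call $K$ \emph{centered} if $\int_Kx\,d\gamma=0$.

\begin{corollary}\label{conc}
For all convex $K,L$ and all $a,b\ge1$,
$$w_*(aK)\ge aw_*(K),\qquad w_*(aK+bL)\ge aw_*(K)+bw_*(L).$$
\end{corollary}

\begin{proof}
If one of the sets is a half-space, the corresponding left hand side is infinite. Otherwise note that $r_K\ge w(K)$, because $U(r,c)\le\Psi(r)$. A set which dominates $(r,\bc)$ has a translate of measure at least $\Psi(r)$. Apply Theorem~\ref{th2} and \eqref{sum} to all translates of $K$ and $L$.
\end{proof}

\begin{corollary}\label{cent}
Let $K$ be a centered convex set, and let $S$ be a symmetric strip of the same measure. Then
$$\gamma(\lambda K)\ge\gamma(\lambda S)\quad\text{for }\lambda\ge1,\qquad \gamma(\lambda K)\le\gamma(\lambda S)\quad\text{for }0<\lambda\le1 .$$
More generally, $\gamma(AK)\ge\gamma(\lambda S)$ for every linear map $A$ with $|Ax|\ge\lambda|x|$, where $\lambda\ge1$. If $L$ is also centered and $a,b\ge1$, then $w(aK+bL)\ge aw(K)+bw(L)$.
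\end{corollary}

\begin{proof}
Here $\bc_K=0$ and $r_K=w(K)$, so all the lower bounds follow from Theorems~\ref{th1} and~\ref{th2}. The function $y\mapsto\gamma(K-y)$ is log-concave and has zero gradient at the origin. Hence $w_*(K)=w(K)$. For $\lambda\le1$, Corollary~\ref{conc} gives $w(\lambda K)\le w_*(\lambda K)\le\lambda w_*(K)=\lambda w(K)$.
\end{proof}

Without centering, \eqref{S} cannot be reversed for $\lambda<1$. For a quadrant $\gamma(\lambda K)=1/4$ for all $\lambda$, whereas $\gamma_1(\lambda I_K)\to0$ as $\lambda\to0$.

\subsection{Convex hulls}
Theorem~\ref{th2}(i) is a shift inequality for arbitrary sets. Bounds of this type, with half-spaces and symmetric strips as extremizers, were obtained by Kuelbs and Li \cite{KL}. Domination passes to larger sets, so part (ii) and the first lines of its proof give the following.

\begin{corollary}
Let $E$ be measurable with $0<\gamma(E)<1$, and not a half-space. Then $\operatorname{conv}E$ contains the open ball $B(\bc_E,r_E)$. Moreover, $\gamma(\lambda\operatorname{conv}E)\ge\gamma_1(\lambda I_E)$ for all $\lambda\ge1$.
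\end{corollary}

\subsection{The functional form}
Let $F:\R^n\to\R$ be concave. Let $I_F$ be the interval determined by
$$\gamma_1(I_F)=\int\Phi(F)\,d\gamma,\qquad \int_{I_F}y\,d\gamma_1=\Big(\Big|\int x\,\Phi(F)\,d\gamma\Big|^2+\Big(\int\varphi(F)\,d\gamma\Big)^2\Big)^{1/2}.$$
This is the interval attached to the subgraph of $F$ in $\R^{n+1}$. Applying Theorem~\ref{th1} to subgraphs, we obtain a functional S-inequality. For concave functions and $a,b\ge1$ we also obtain a sharpening of the functional Ehrhard inequality studied in \cite{Iv}.

\begin{corollary}
Let $F_1,F_2:\R^n\to\R$ be concave and let $a,b\ge1$. Then
\begin{gather*}
\int\Phi\big(aF_1(x/a)\big)\,d\gamma(x)\ge\gamma_1(aI_{F_1}),\\
\int\sup_{ax+by=z}\Phi\big(aF_1(x)+bF_2(y)\big)\,d\gamma(z)\ge\gamma_1(aI_{F_1}+bI_{F_2}).
\end{gather*}
\end{corollary}

\subsection{Lattice coverings and balancing of vectors}
Put $w_0=\Psi^{-1}(1/2)$, and let $K$ be closed and convex with $\gamma(K)\ge1/2$. Banaszczyk and Szarek \cite{BS} proved that $\mathcal Z+K=\R^n$ for every full-rank lattice $\mathcal Z$ generated by vectors of length at most $2w_0$. Banaszczyk \cite{Ba} proved that if $K$ is bounded, then any finite family of vectors of length at most $1/5$ has a signed sum in $K$. For symmetric sets the S-inequality extends both statements to smaller measures. We can now do this without symmetry.

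\begin{corollary}
Let $K$ be closed and convex with $\gamma(K)\le1/2$.
\begin{itemize}
\item[(i)] If a full-rank lattice $\mathcal Z$ is generated by vectors of length at most $2w(K)$, then $\mathcal Z+K=\R^n$. The constant $2w(K)$ is optimal.
\item[(ii)] If $K$ is bounded and centered, then any finite family of vectors of length at most $w(K)/(5w_0)$ has a signed sum in $K$.
\end{itemize}
\end{corollary}

\begin{proof}
Put $\lambda=w_0/w(K)\ge1$. By Theorem~\ref{th2}, some translate of $\lambda K$ has measure at least $1/2$; for half-spaces this is obvious. If $K$ is centered, no translation is needed. Apply the two quoted results and rescale. The strip $\{|x_1|\le w\}$ and the lattices $(2w+\varepsilon)\mathbb Z^n$ show that the constant in (i) cannot be increased.
\end{proof}

\section{Appendix}

The two inequalities in the next lemma are hyperbolic versions of Wilker's inequality.

\begin{lemma}\label{wilker}
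For $s>0$ we have $\Theta+1\ge2T$ and $T+T/\Theta\ge2$.
\end{lemma}

\begin{proof}
The first inequality is equivalent to
$$\tfrac14(\cosh3s-\cosh s)+s\sinh s-2s^2\cosh s\ge0 .$$
The coefficient of $s^{2k}/(2k)!$ on the left is $(9^k-1)/4+2k-4k(2k-1)$. It vanishes for $k\le2$ and is positive for $k\ge3$.

With $y=2s$, the second inequality is equivalent to
$$\tfrac14y\sinh y+\tfrac14y^2-\cosh y+1\ge0 .$$
Here the coefficient of $y^{2k}/(2k)!$ is $0$ for $k\le1$, and $k/2-1$ for $k\ge2$.
\end{proof}

\begin{lemma}\label{wron}
For $r,c>0$ we have $(c-r\tau)\,\cI(u)\ge p\,\cI'(u)$.
\end{lemma}

\begin{proof}
Fix $c$. As $r$ increases from $0$ to $\infty$, $u$ increases from $0$ to $1$. Regard $p$ as a function of $u$. Since $d/du=\Sigma^{-1}\partial_r$, we have
$$p'=c-r\tau,\qquad pp''=-g,\qquad\text{where}\quad g=1-\frac{1-s\tanh s}{\cosh^2s}.$$
The function $g$ increases until it reaches $1$, and it stays above $1$ afterwards. So $\min(g,1)$ is nondecreasing. Recall that $\cI\cI''=-1$ and $p<\cI$.

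We must show that $W=p'\cI-p\cI'$ is nonnegative. As $u\to0$ or $u\to1$ we have $|p\cI'|\le|\cI\cI'|\to0$. Also $p'\cI\to0$, because $|p'|\le c+r$ and $1-u\le2\Phi(c-r)$. Thus $W\to0$ at both ends. Furthermore,
$$W'=\frac p\cI-g\,\frac\cI p,\qquad \Big(\frac p\cI\Big)'=\frac W{\cI^2}.$$
As $p<\cI$, the sign of $W'$ is the sign of $(p/\cI)^2-\min(g,1)$. On a maximal interval where $W<0$ this difference decreases. So there $W'$ can change sign only from plus to minus. This is impossible for a negative function which tends to zero at both ends of the interval.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BQ} D.~Bakry, Z.~Qian, \emph{Some new results on eigenvectors via dimension, diameter, and Ricci curvature}, Adv. Math. 155 (2000), 98--153.

\bibitem{Ba} W.~Banaszczyk, \emph{Balancing vectors and Gaussian measures of $n$-dimensional convex bodies}, Random Structures Algorithms 12 (1998), 351--360.

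\bibitem{BS} W.~Banaszczyk, S.~Szarek, \emph{Lattice coverings and Gaussian measures of $n$-dimensional convex bodies}, Discrete Comput. Geom. 17 (1997), 283--286.

\bibitem{BH} F.~Barthe, N.~Huet, \emph{On Gaussian Brunn--Minkowski inequalities}, Studia Math. 191 (2009), 283--304.

\bibitem{Bo1} C.~Borell, \emph{The Ehrhard inequality}, C. R. Math. Acad. Sci. Paris 337 (2003), 663--666.

\bibitem{Bo2} C.~Borell, \emph{Inequalities of the Brunn--Minkowski type for Gaussian measures}, Probab. Theory Related Fields 140 (2008), 195--205.

\bibitem{Eh} A.~Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983), 281--301.

\bibitem{Ha} R.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986), 153--179.

\bibitem{Iv} P.~Ivanisvili, \emph{Boundary value problem and the Ehrhard inequality}, arXiv:1605.04840.

\bibitem{IV} P.~Ivanisvili, A.~Volberg, \emph{Bellman partial differential equation and the hill property for classical isoperimetric problems}, arXiv:1506.03409.

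\bibitem{Kr} P.~Kr\"oger, \emph{On the spectral gap for compact manifolds}, J. Differential Geom. 36 (1992), 315--330.

\bibitem{KL} J.~Kuelbs, W.~V.~Li, \emph{Some shift inequalities for Gaussian measures}, in: High Dimensional Probability, Progr. Probab. 43, Birkh\"auser, 1998.

\bibitem{KS} S.~Kwapie\'n, J.~Sawa, \emph{On some conjecture concerning Gaussian measures of dilatations of convex symmetric sets}, Studia Math. 105 (1993), 173--187.

\bibitem{LS} H.~J.~Landau, L.~A.~Shepp, \emph{On the supremum of a Gaussian process}, Sankhy\=a Ser. A 32 (1970), 369--378.

\bibitem{La} R.~Lata\l a, \emph{On some inequalities for Gaussian measures}, Proc. ICM 2002; arXiv:math/0304343.

\bibitem{LO} R.~Lata\l a, K.~Oleszkiewicz, \emph{Gaussian measures of dilatations of convex symmetric sets}, Ann. Probab. 27 (1999), 1922--1938.

\bibitem{LSX} Y.~Liu, Q.~Sun, G.~Xiong, \emph{The centered logarithmic Brunn--Minkowski inequality}, arXiv:2610.10152.

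\bibitem{Li} G.~Livshyts, \emph{On a conjectural symmetric version of Ehrhard's inequality}, arXiv:2103.11433.

\bibitem{MNT} E.~Milman, S.~Nakamura, H.~Tsuji, \emph{Gaussian inequalities with different covariance matrices -- the heterovariant Gaussian Brunn--Minkowski inequality}, arXiv:2610.13596.

\bibitem{NT} S.~Nakamura, H.~Tsuji, \emph{The Gaussian correlation inequality for centered convex sets and the case of equality}, preprint, 2025.

\bibitem{OA} OpenAI, \emph{The logarithmic Brunn--Minkowski conjecture}, preprint, 2026.

\bibitem{PP} G.~Paouris, R.~Pathak, \emph{Optimal mean width and metric entropy estimates for convex bodies}, arXiv:2607.29522.

\bibitem{SZ} V.~N.~Sudakov, V.~A.~Zalgaller, \emph{Some problems on centrally symmetric convex bodies}, Zap. Nauchn. Sem. LOMI 45 (1974), 75--82.

\end{thebibliography}

\end{document}
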